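\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\title{Singularity of hitting measures in variable negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}{Question}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\H{\mathbb H}
\def\P{\mathcal P}
\def\X{\mathbf X}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\begin{document}

\begin{abstract}
We prove the singularity conjecture for closed surfaces of variable negative curvature. The hitting measure of a finitely supported random walk is singular to the Patterson--Sullivan measure, to the visual measures, and to the Gibbs measure of every smooth potential. The proof uses a new obstruction to a Green metric being almost-isometric to a given metric. As an application, we prove the generalized singularity conjecture for free and surface subgroups of semisimple Lie groups.
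\end{abstract}

\maketitle

\section{\bf Introduction}

Call a probability measure $\mu$ on a group $\Gamma$ {\it admissible} if its support is finite and generates $\Gamma$ as a semigroup. The {\it Green function} $G(x,y)$ is the expected number of visits to $y$ made by the $\mu$-random walk started at $x$. Up to an additive constant, $d_\mu=-\log G$ is a possibly asymmetric metric, the {\it Green metric}. When $\Gamma$ is hyperbolic, the walk converges to a point of $\partial\Gamma$, whose law is the {\it hitting measure} $\nu$. If $\Gamma$ is the fundamental group of a closed negatively curved manifold, then $\partial \Gamma$ also carries measures defined by the geometry, and one would like to know whether $\nu$ can be equivalent to one of them.

The {\it singularity conjecture} of Kaimanovich and Le Prince \cite{KL} predicts that it cannot, for Lebesgue measure on the boundary of a symmetric space. For hyperbolic surfaces with cusps this follows from \cite{GL}. The case of closed hyperbolic surfaces was settled recently by Kosenko--Tiozzo \cite{KT} and by B\'enard \cite{Be}. Bogachev \cite{Bo} then treated cocompact Kleinian groups and further real hyperbolic lattices. These results all concern constant curvature. The analogue for word metrics is proved in \cite{GMM}, using the integrality of word length. In variable curvature, Gekhtman and Tiozzo \cite{GT} showed that $\nu$ is singular to all Gibbs measures for geometrically finite actions that are not convex cocompact. Kim and Zimmer \cite{KZ} extended this for Patterson--Sullivan measures, and posed the general {\it Singularity Problem}. To our knowledge, its most basic cocompact instance has remained open.

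\begin{ques}
On a closed surface of variable negative curvature, can the hitting measure of an admissible random walk be equivalent to the Patterson--Sullivan measure, or to the visual measures?
\end{ques}

We show that it cannot, and the same is true for a much larger family of measures. Below, $U$ denotes the function on the unit tangent bundle $SM$ giving the curvature of the unstable horocycles.

\begin{thm}\label{main}
Let $M$ be a closed orientable surface with a $C^\infty$ metric of negative curvature, and let $\mu$ be an admissible measure on $\pi_1(M)$. Let $F=F_0-qU$, where $F_0\in C^\infty(SM)$ and $q\in\R$. Then the hitting measure of $\mu$ is singular to the Gibbs measure of $F$ on $\partial\tilde M$.
\end{thm}

Some regularity is needed, since $\nu$ is always equivalent to the Gibbs measure of a H\"older potential \cite{INO,Le}. Theorem \ref{main} says that this potential is never smooth, a statement which goes beyond \cite{Be,KT} in constant curvature as well. For the classical measures we obtain:

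\begin{cor}\label{classical}
For $M$ and $\mu$ as above, $\nu$ is singular to the Patterson--Sullivan measure, to the visual measures, and to the harmonic measures of Brownian motion. Moreover, the asymptotic entropy of $\mu$ is strictly less than its drift in $\tilde M$ times the volume entropy of $\tilde M$.
\end{cor}

Our strategy comes from work of Kar, Lafont and Schmidt \cite{KLS} on {\it almost-isometries}, the quasi-isometries with multiplicative constant one. They turn an almost-isometry into an equality of marked length spectra, by iterating group elements until the additive error disappears, and then appeal to a rigidity theorem. They also rule out almost-isometries by means of a growth invariant, the volume entropy. In our setting, non-singular measures give an almost-isometry between the Green metric and a geometric length function. The entropies of the two always agree after scaling, so we need a finer invariant.

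Given a marked length spectrum $\ell$, and elements $\alpha,\sigma$ with no common fixed point in $\partial\Gamma$, define the {\it winding sequence} and its generating function by
\begin{equation}\label{winding}
W(n)=\lim_{k\to\infty}\exp\big(\ell(\alpha^k)-\ell(\alpha^k\sigma^n)\big),\qquad Z(s)=\sum_{n\geq n_0}W(n)e^{sn}.
\end{equation}
Here $n_0$ is any sufficiently large integer. The sequence measures the cost of winding $n$ times around $\sigma$.

\begin{thm}\label{poles}
Let $\Gamma$ be a nonabelian free group of finite rank, or the fundamental group of a closed orientable hyperbolic surface. If $\ell$ is the marked length spectrum of the Green metric of an admissible measure, then $Z$ extends meromorphically to $\C$. The number of its poles in the region $0<\Re s\leq E$, $0\leq \Im s<2\pi$, counted with multiplicity, is $O(\log E)$ as $E\to\infty$.
\end{thm}

Geometric length spectra turn out to have many more poles than this. Theorem \ref{poles} also applies in higher rank, where Kim and Zimmer \cite{KZ} conjecture that the stationary measure is singular to every coarse Patterson--Sullivan measure on the Furstenberg boundary. We confirm this for two classes of groups, which include the Zariski dense Hitchin and Schottky groups.

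\begin{cor}\label{higher}
Let $\mathbf G$ be a connected semisimple Lie group with finite center and no compact factors. Let $\Gamma<\mathbf G$ be a Zariski dense discrete subgroup, isomorphic to one of the groups in Theorem \ref{poles}. For every admissible $\mu$, the $\mu$-stationary measure on the Furstenberg boundary is singular to every coarse Iwasawa Patterson--Sullivan measure of $\Gamma$.
\end{cor}

Section \ref{prelim} collects background material. In Section \ref{proofmain} we deduce Theorem \ref{main} and Corollary \ref{classical} from Theorem \ref{poles}. Section \ref{proofpoles}, which is independent of Section \ref{proofmain}, contains the proofs of Theorem \ref{poles} and Corollary \ref{higher}. Some open questions appear in Section \ref{remarks}. We do not use the results of \cite{Be,Bo,KT}.

\section{\bf Preliminaries}\label{prelim}

Throughout, $\Gamma$ is one of the groups in Theorem \ref{poles}. We fix a convex cocompact action on $\H^2$ and identify $\Gamma$ with an orbit. A nontrivial element $\gamma$ has attracting and repelling fixed points $\gamma^\pm\in\partial\Gamma$. We write $A\asymp B$ when $A/B$ is bounded above and below by positive constants.

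\subsection{\bf Length functions and almost-isometries}

\begin{defn}
A {\it length function} is a left-invariant function $d:\Gamma\times\Gamma\to\R$ with the following properties.
\begin{enumerate}
\item[(L1)] For every $R$, the quantity $d(x,z)-d(x,y)-d(y,z)$ is bounded over all triples with $y$ within $R$ of the geodesic $[x,z]$.
\item[(L2)] If $\gamma\in\Gamma$ and $\xi,\eta\in\partial\Gamma$ satisfy $\xi\notin\{\eta,\gamma\eta\}$, then $d(x,\gamma y)-d(x,y)$ has a limit $\delta_d(\gamma;\xi,\eta)$ as $x\to\xi$ and $y\to\eta$.
\end{enumerate}
Its {\it marked length spectrum} is $\ell_d(\gamma)=\lim_n d(e,\gamma^n)/n$. Two length functions are {\it almost-isometric} if their difference is bounded.
\end{defn}

By the Morse lemma, (L1) does not depend on the space in which geodesics are drawn. It implies that the limit $\ell_d$ exists. The first assertion below is the observation used in \cite{KLS}. The second is a version of Otal's method for recovering cross ratios from lengths \cite{Ot}.

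\begin{lem}\label{MLS}
Almost-isometric length functions have the same marked length spectrum. Moreover, if $\alpha\neq e$ and $\gamma\alpha^+\neq\alpha^-$, then
$$\lim_{k\to\infty}\big(\ell_d(\alpha^k\gamma)-\ell_d(\alpha^k)\big)=\delta_d(\gamma;\alpha^-,\alpha^+).$$
\end{lem}

\begin{proof}
A bounded difference disappears on dividing by $n$, which gives the first claim. For the second, write $\delta$ for the right hand side and fix $\epsilon>0$. Choose neighborhoods $N^\pm$ of $\alpha^\pm$ in $\Gamma\cup\partial\Gamma$ such that $|d(x,\gamma y)-d(x,y)-\delta|<\epsilon$ for $x\in N^-$ and $y\in N^+$, and such that $\alpha^+$ is not in the closure of $\gamma^{-1}N^-$.

Let $a=\alpha^k$ with $k$ large. Then all positive powers of $a$ lie in $N^+$, and $a^{-1}$ maps $\{e\}\cup\gamma^{-1}N^-$ into $N^-$. Hence $x_j=a^{-1}(\gamma^{-1}a^{-1})^j$ lies in $N^-$ for all $j\geq0$. Put $g_j=(a\gamma)^ja^{N-j+1}$. For $0\leq j<N$,
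$$d(e,g_{j+1})-d(e,g_j)=d(x_j,\gamma a^{N-j})-d(x_j,a^{N-j}),$$
which is within $\epsilon$ of $\delta$. Summing over $j$, dividing by $N$ and letting $N\to\infty$ gives $|\ell_d(a\gamma)-\ell_d(a)-\delta|\leq\epsilon$.
\end{proof}

In particular, the winding sequence of $\ell_d$ is defined for large $n$, and
\begin{equation}\label{Wdelta}
W(n)=\exp\big(-\delta_d(\sigma^n;\alpha^-,\alpha^+)\big).
\end{equation}

\subsection{\bf Green functions}

Replacing $\mu$ by $(\mu+\delta_e)/2$ doubles $G$ and leaves $\nu$ unchanged, so we assume $\mu(e)>0$. Let $Pf(x)=\sum_\gamma\mu(\gamma)f(x\gamma)$. Kesten's theorem, applied to $P^*P$, shows that $P$ has norm $\rho<1$ on $\ell^2(\Gamma)$. So $G$ is the kernel of the bounded operator $(1-P)^{-1}$. It decays exponentially, and therefore $\ell_\mu:=\ell_{d_\mu}$ is positive on nontrivial elements. Let $J$ bound the distance in $\H^2$ covered by one step.

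We use Ancona's theorem \cite{An}, \cite[\S27]{Wo}: the function $d_\mu$ satisfies (L1), the ratio $G(x,y)/G(e,y)$ converges as $y\to\eta\in\partial\Gamma$, and its limit is $(dx_*\nu/d\nu)(\eta)$. Applied to the reversed walk, it shows that $G(x,y)/G(x,e)$ converges as $x\to\xi\in\partial\Gamma$.

The next lemma is a form of the classical decomposition of a path at a barrier. The pairing $\langle\cdot,\cdot\rangle$ is bilinear, and $\Gamma$ acts on functions by left translation.

\begin{lem}\label{cutoff}
Let $H^-,H^+\subset\H^2$ be half-planes whose ideal boundaries contain $\xi,\eta\in\partial\Gamma$, respectively, in their interiors. There are $a,b\in\ell^2(\Gamma)$, supported within $J$ of the lines bounding $H^-$ and $H^+$ respectively, such that
$$\lim_{x\to\xi,\ y\to\eta}\frac{G(x,\gamma y)}{G(x,e)G(e,y)}=\langle a,G\gamma b\rangle$$
whenever the distance between $H^-$ and $\gamma H^+$ exceeds $2J$.
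\end{lem}

\begin{proof}
Let $\chi$ be the indicator function of $H^+$, let $y\in H^+$, and put $b_y=(P\chi-\chi P)G(\cdot,y)$. Since $(1-P)G(\cdot,y)=\delta_y$, we have $(1-P)\big((1-\chi)G(\cdot,y)\big)=b_y$. Thus $G(\cdot,y)=Gb_y$ outside $H^+$.

The function $b_y$ is supported within $J$ of the line bounding $H^+$, and $|b_y|\leq G(\cdot,y)$. For $y$ near $\eta$, the geodesics from this support to $y$ pass within a bounded distance of $e$. By (L1), $b_y/G(e,y)$ is therefore dominated by a multiple of $G(\cdot,e)\in\ell^2(\Gamma)$. It converges pointwise as $y\to\eta$, hence in $\ell^2(\Gamma)$, to some $b$.

The same argument for the reversed walk gives functions $a_x$, for $x\in H^-$, such that $G(x,z)=\sum_{z'}a_x(z')G(z',z)$ for $z\notin H^-$, and $a_x/G(x,e)\to a$ in $\ell^2(\Gamma)$. As $x\notin\gamma H^+$ and the support of $\gamma b_y$ misses $H^-$,
$$G(x,\gamma y)=\sum_zG(x,z)(\gamma b_y)(z)=\langle a_x,G\gamma b_y\rangle.$$
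Now pass to the limit.
\end{proof}

The limit in Lemma \ref{cutoff} is positive by (L1). Taking the half-planes small, we see that $d_\mu$ satisfies (L2), so it is a length function.

\subsection{\bf Gibbs measures}

Let $M$ be as in Theorem \ref{main}, with $\Gamma=\pi_1(M)$ and basepoint $o\in\tilde M$. Denote the geodesic flow by $\varphi_t$, its generator by $\X$, and its contact form by $\theta$. For a H\"older function $F$ on $SM$, let $d_F(x,y)$ be the integral of $-F$ along the geodesic from $x$ to $y$. We refer to \cite[Chapters 3 and 7]{PPS} for the following facts.

The function $d_F(x,y)-d_F(x',y)$ converges as $y$ tends to a boundary point, and likewise with the two variables exchanged. The restriction of $d_F$ to $\Gamma o$ is a length function, whose marked length spectrum we call $\ell_F$. After subtracting its pressure from $F$, there is a unique probability measure $m_F$ on $\partial\tilde M$, the {\it Gibbs measure}, with
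$$\frac{d\gamma_*m_F}{dm_F}(\eta)=\lim_{y\to\eta}\exp\big(d_F(o,y)-d_F(\gamma o,y)\big).$$
Constant potentials give the Patterson--Sullivan measure, and $F=-U$ gives a measure equivalent to the visual measures.

Let $U>0>S$ be the logarithmic derivatives of the unstable and stable Jacobi fields. They are H\"older continuous, and the Riccati equation gives
\begin{equation}\label{riccati}
U+S=-\X\log(U-S).
\end{equation}
The function $U$ is smooth along weak unstable leaves, and $S$ along weak stable leaves, with uniformly bounded derivatives of each order.

\subsection{\bf Rigidity statements}\label{rigidity}

Let $\sigma\in\Gamma$ be primitive. Take a small disc $\Sigma\subset S\tilde M$ transverse to the flow, through a vector tangent to the axis of $\sigma$ and pointing to $\sigma^+$. Let $T(p)$ be the time taken by $p\in\Sigma$ to reach $\sigma\Sigma$, and let $\P(p)=\sigma^{-1}\varphi_{T(p)}p$ be the Poincar\'e map. By Sternberg's theorem \cite{St,BLW}, there are $C^\infty$ coordinates near the fixed point in which $d\theta=du\wedge dv$ and
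\begin{equation}\label{normal}
\P(u,v)=\big(e^{\lambda(I)}u,\ e^{-\lambda(I)}v\big),\qquad I=uv,\qquad \lambda(I)=\lambda_0+\lambda_1I+O(I^2),
\end{equation}
with $\lambda_0>0$. The first Birkhoff invariant $\lambda_1$ is, up to a nonzero factor, the period of the Anosov cocycle. Its vanishing forces the weak foliations to be smooth \cite{HK}, which in turn forces constant curvature \cite{Gh}.

\begin{thm}[Hurder--Katok, Ghys]\label{HKG}
If $\lambda_1=0$ for every closed geodesic, then $M$ has constant curvature.
\end{thm}

For $F_0\in C^\infty(SM)$, put $f(p)=\int_0^{T(p)}F_0(\varphi_tp)\,dt$, and let $f_k$ be the Taylor coefficient of $u^kv^k$ in $f$. By (\ref{normal}), adding a coboundary $\psi\circ\P-\psi$ to $f$ does not change the $f_k$. We have $\P^*\theta-\theta=dT$, the form $\theta-u\,dv$ is exact on $\Sigma$, and $\P^*(u\,dv)=u\,dv-I\lambda'(I)\,dI$. It follows that
\begin{equation}\label{time}
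T_1=0,\qquad T_2=-\lambda_1/2.
\end{equation}

Foulon and Hasselblatt \cite{FH} attach to a smooth volume-preserving Anosov flow on a closed $3$-manifold its {\it longitudinal KAM cocycle}, whose period on a closed orbit is the mixed derivative $\partial_u\partial_v$ of the return time. They prove that if these periods all vanish, then the flow preserves a smooth $1$-form equal to $1$ on its generator. We need the following consequence.

\begin{prop}\label{FHprop}
If $f_1=0$ for every closed geodesic, then $F_0=c+\beta(\X)$ for a constant $c$ and a smooth closed $1$-form $\beta$ on $SM$.
\end{prop}

\begin{proof}
Choose a constant $C$ with $F_0+C>0$. The flow of $\X/(F_0+C)$ is Anosov and preserves a smooth volume. Its return time to $\Sigma$ is $f+CT$, whose mixed derivative vanishes by (\ref{time}). Changing the transversal only adds a coboundary. So there is a smooth invariant $1$-form $\theta'$ with $\theta'(\X)=F_0+C$. Since $\iota_\X d\theta'=0$, the form $d\theta'$ is a multiple of $d\theta$ by an invariant function, which is a constant $c'$ by transitivity. Take $\beta=\theta'-c'\theta$ and $c=c'-C$.
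\end{proof}

\section{\bf Proof of Theorem \ref{main} and applications}\label{proofmain}

We argue by contradiction, in three steps. If $\nu$ and $m_F$ are not singular, then $d_\mu$ and $d_F$ are almost-isometric, so they have the same winding sequences. We next expand the winding sequence of $d_F$ using the normal form (\ref{normal}). Nonzero invariants $\lambda_1$ or $f_1$ create poles of high order, which Theorem \ref{poles} forbids. The rigidity statements then reduce us to constant curvature, where an explicit formula again shows too many poles.

\subsection{Producing an almost-isometry}

We subtract the pressure from $F_0$, so that $F$ has pressure zero. The next lemma is known in several forms \cite{BHM,GT,KZ}. On the circle it has a short proof.

\begin{lem}\label{AI}
If $\nu$ and $m_F$ are not mutually singular, then $d_\mu$ and $d_F$ are almost-isometric.
\end{lem}

\begin{proof}
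Write $(m_1,d_1)=(\nu,d_\mu)$ and $(m_2,d_2)=(m_F,d_F)$. Both measures are quasi-invariant and so have full support. Fix a large $R$, and let $O(\gamma)$ be the arc of endpoints of rays from $o$ that meet $B(\gamma o,R)$. By (L1),
\begin{equation}\label{shadow}
m_i(\gamma^{-1}B)\asymp e^{d_i(e,\gamma)}m_i(B)\qquad\text{for Borel sets } B\subset O(\gamma),
\end{equation}
uniformly in $\gamma$. The arc $\gamma^{-1}O(\gamma)$ contains a visual half-circle at $o$, so $m_i(O(\gamma))\asymp e^{-d_i(e,\gamma)}$. It is thus enough to show that $m_1\asymp m_2$.

By hypothesis, $m_1\asymp m_2$ on some Borel set $A$ of positive measure. The differentiation theorem holds for any finite measure on the circle, along arcs containing a given point. So we may choose a point $\eta\in A$ that is a density point of $A$ for both measures. Let $\gamma_ko\to\eta$ within $R$ of the ray from $o$ to $\eta$, and put $O_k=O(\gamma_k)$. Then $m_i(O_k\setminus A)/m_i(O_k)\to0$. Hence $m_1(O_k)\asymp m_2(O_k)$, and $(d_1-d_2)(e,\gamma_k)$ is bounded.

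By (\ref{shadow}), $m_1\asymp m_2$ on $\gamma_k^{-1}(O_k\cap A)$ uniformly in $k$, while $m_i(\gamma_k^{-1}(O_k\setminus A))\to0$. Along a subsequence, the arcs $\gamma_k^{-1}O_k$ contain a fixed open arc, and in the limit $m_1\asymp m_2$ on this arc. Finitely many of its translates cover the circle, and each element of $\Gamma$ has Radon--Nikodym derivatives bounded above and below. So $m_1\asymp m_2$ everywhere.
\end{proof}

In view of Lemma \ref{MLS}, it remains to show that $\ell_F=\ell_\mu$ is impossible.

\subsection{Expanding the winding sequence}

Fix a primitive $\sigma$, and an element $\alpha$ having no fixed point in common with it. We use the notation of Section \ref{rigidity}. The idea of reading Birkhoff invariants from orbits that spiral near a periodic orbit appears, for billiards, in \cite{DKL}.

\begin{prop}\label{expansion}
Let $W$ be the winding sequence of $\ell_F$, and put $x=e^{-n\lambda_0}$ and $y=nx$. After shifting the index of $W$, there are real numbers $\kappa$ and $c_{ij}$, with $c_{00}>0$, such that for every $K$,
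\begin{equation}\label{exp}
W(n)=e^{\kappa n}\Big(\sum_{i+j<K}c_{ij}x^iy^j+O(y^K)\Big)\qquad(n\to\infty).
\end{equation}
There is also $\zeta_0\neq0$ such that, under the change of variable $\zeta_0y=te^{\lambda_1t}$ near $0$:
\begin{enumerate}
\item $\sum_jc_{0j}y^j=c_{00}\,e^{(f_1-q\lambda_1)t}(1+\lambda_1t)^{-q}$;
\item if $q=0$ and $f_1=0$, then $\sum_jc_{1j}y^{j+1}=(c_{10}/\zeta_0)\,t+c_{00}f_2\,t^2$.
\end{enumerate}
\end{prop}

\begin{proof}
{\it The spiralling geodesics.} Put $\xi=\sigma^{-j}\alpha^-$ and $\eta=\sigma^j\alpha^+$, with $j$ large and fixed. By (\ref{Wdelta}), after shifting the index by $2j$,
\begin{equation}\label{renorm}
\log W(n)=\text{const}-\lim_{z\to\xi,\ z'\to\eta}\big(d_F(z,\sigma^nz')-d_F(z,o)-d_F(o,z')\big).
\end{equation}
Let $C^-\subset\Sigma$ consist of the vectors with backward endpoint $\xi$, and $C^+\subset\Sigma$ of those with forward endpoint $\eta$. These are smooth curves, cut out by a weak unstable and a weak stable leaf. For large $j$ they cross the $v$-axis and the $u$-axis respectively, transversally and away from the origin, inside a box on which (\ref{normal}) holds. Near the crossings we parametrize them by $I$:
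$$p^-(I)=\big(I/v_-(I),\ v_-(I)\big),\qquad p^+(I)=\big(u_+(I),\ I/u_+(I)\big).$$
Put $\zeta=u_+v_-$ and $\zeta_0=\zeta(0)\neq0$. Then $\P^np^-(I)=p^+(I)$ precisely when
\begin{equation}\label{In}
I=\zeta(I)e^{-n\lambda(I)}.
\end{equation}
Write $\lambda(I)=\lambda_0+I\lambda_*(I)$ and $I=x\iota$. Equation (\ref{In}) becomes $\iota=\zeta(x\iota)\exp(-y\iota\lambda_*(x\iota))$. By the implicit function theorem it has a solution $\iota(x,y)$, smooth near $(0,0)$, with $\iota(0,0)=\zeta_0$. For large $n$ this gives a solution $I=I_n$, whose orbit stays in the box. So the geodesic from $\xi$ to $\sigma^n\eta$ passes through $p^-(I_n)$ and $\sigma^np^+(I_n)$.

Splitting the integral in (\ref{renorm}) at these two vectors, we get
\begin{equation}\label{split}
\log W(n)=\text{const}-B^-(p^-(I_n))+\int_{p^-(I_n)}^{\sigma^np^+(I_n)}F-B^+(p^+(I_n)).
\end{equation}
Here, identifying a vector with its footpoint,
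$$B^-(p)=\lim_{z\to\xi}\big(d_F(z,p)-d_F(z,o)\big),\qquad B^+(p)=\lim_{z\to\eta}\big(d_F(p,z)-d_F(o,z)\big).$$
The right hand side of (\ref{split}) is linear in $F$, so we treat $F_0$ and $-U$ separately. Below, ``smooth'' refers to functions independent of $n$.

\vskip5pt
{\it The contribution of $F_0$.} The functions $B^\pm$ are smooth on $C^\pm$. Indeed, their derivatives along strong stable or unstable leaves are given by exponentially convergent integrals, as in \cite{LMM}. The middle term is $\sum_{j<n}f(\P^jp^-(I_n))$. Iterating the identity $f(u,v)=f(u,0)+f(0,v)-f(0,0)+uv\,g(u,v)$, in which $g$ is smooth, gives
$$f=\sum_{k<K}I^k\big(f_k+a_k(u)+b_k(v)\big)+O(|I|^K),\qquad a_k(0)=b_k(0)=0.$$
We have $a_k(u)+b_k(v)=\psi_k\circ\P-\psi_k$, where
$$\psi_k=\sum_{j\geq1}a_k(e^{-j\lambda(I)}u)-\sum_{j\geq0}b_k(e^{-j\lambda(I)}v),$$
and these series converge with all derivatives. Since $I$ is $\P$-invariant, the coboundaries telescope. So $F_0$ contributes to (\ref{split}) a smooth function of $I_n$, plus
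$$n\sum_{k<K}f_kI_n^k+O(n|I_n|^K).$$

\vskip5pt
{\it The contribution of $-U$.} The function $B^-$ is smooth on $C^-$, because $U$ is smooth along weak unstable leaves. By (\ref{riccati}), the function $B^+-\log(U-S)$ agrees up to a constant with the corresponding limit for the integrals of $-S$, so it is smooth on $C^+$. The middle term is $-\log j$, where $j$ is the length at $\sigma^np^+(I_n)$ of the unstable Jacobi field that has length one at $p^-(I_n)$.

The product $j\cdot(U-S)(p^+(I_n))$ is the Wronskian of this field with the stable Jacobi field of length one at $\sigma^np^+(I_n)$. The Wronskian is the symplectic form, and the two fields project to tangent vectors of $\P^nC^-$ and $C^+$. So, up to a smooth function of $I_n$, the contribution of $-U$ is
$$-\log\big|d\theta\big(D\P^n\dot p^-(I_n),\ \dot p^+(I_n)\big)\big|.$$
In the coordinates $(I,\log|u|)$ we have $d\theta=d\log|u|\wedge dI$, and the two vectors are $(1,\ 1/I-v_-'/v_-+n\lambda')$ and $(1,\ u_+'/u_+)$. Their product is $\pm(1/I-\zeta'/\zeta+n\lambda')$.

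\vskip5pt
{\it The expansion.} Combining the two contributions with (\ref{In}), we find a smooth positive function $A$, depending on $K$, such that at $I=I_n$,
$$W(n)=A(I)\exp\Big(n\sum_{k<K}f_kI^k-nq\lambda(I)\Big)\Big(1-I\frac{\zeta'}{\zeta}+nI\lambda'\Big)^{-q}\big(1+O(nx^K)\big).$$
Put $\kappa=f_0-q\lambda_0$, and substitute $I=x\iota$ and $nI=y\iota$. This gives $W(n)=e^{\kappa n}\big(\Phi_K(x,y)+O(y^K)\big)$, with $\Phi_K$ smooth near $(0,0)$. Taylor's formula yields (\ref{exp}). The coefficients do not depend on $K$, by uniqueness of asymptotic expansions in the sequences $n^je^{-kn\lambda_0}$.

Finally, take $K\geq3$ and put $t=y\,\iota(0,y)$, so that $te^{\lambda_1t}=\zeta_0y$. Setting $x=0$ in $\Phi_K$ gives (1). If $q=f_1=0$, then $\Phi_K=A(x\iota)\exp(f_2xy\iota^2+O(x^2))$. Hence $y\,\partial_x\Phi_K(0,y)=A'(0)t+A(0)f_2t^2$, which is (2).
\end{proof}

\subsection{Comparing the marked length spectra}

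\begin{lem}\label{vanish}
Suppose $\ell_F=\ell_\mu$. Then the following hold at every closed geodesic.
\begin{enumerate}
\item If $q\neq0$, then $\lambda_1=0$.
\item If $q=0$, then $f_1=0$ and $\lambda_1f_2=0$.
\end{enumerate}
\end{lem}

\begin{proof}
By (\ref{exp}), if $c_{ij}\neq0$ then $Z$ has a pole of order at least $j+1$ at $s=(i+j)\lambda_0-\kappa$. Theorem \ref{poles} gives $j\leq C\log(i+j+2)$ for such pairs. So for fixed $i$, only finitely many $c_{ij}$ are nonzero. The two series in Proposition \ref{expansion} are therefore polynomials in $y$, that is, finite linear combinations of the functions
\begin{equation}\label{span}
t^je^{j\lambda_1t},\qquad j\geq0.
\end{equation}
Recall that the functions $t^je^{at}$, for distinct pairs $(j,a)$, are linearly independent.

Suppose $q\neq0$ and $\lambda_1\neq0$. Since $(1+\lambda_1t)^{-q}$ must extend to an entire function, $-q$ is a positive integer. The first series then contains one exponential multiplied by two different powers of $t$. No combination of the functions (\ref{span}) does, and (1) follows.

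If $q=0$, the first series is $c_{00}e^{f_1t}$, which lies in the span of (\ref{span}) only if $f_1=0$. The second series is then a polynomial in $t$ without constant term. If $\lambda_1\neq0$, it must vanish, so $f_2=0$.
\end{proof}

\subsection{Concluding the proof}

Suppose $\ell_F=\ell_\mu$. If $q\neq0$, then Lemma \ref{vanish} and Theorem \ref{HKG} show that $M$ has constant curvature, so $U$ is constant. We may therefore assume $q=0$.

By Lemma \ref{vanish} and Proposition \ref{FHprop}, $F=c+\beta(\X)$ with $\beta$ closed. As $H^1(SM;\R)=H^1(M;\R)$, the periods of $\beta$ on closed geodesics define a homomorphism $\beta:\Gamma\to\R$. Writing $\ell_M$ for the marked length spectrum of $M$, we have
$$\ell_F=-c\,\ell_M-\beta.$$
Since $\ell_F(\gamma)+\ell_F(\gamma^{-1})>0$ for $\gamma\neq e$, the constant $c$ is negative. At each closed geodesic, $f$ equals $cT$ plus a constant and a coboundary, so $f_2=-c\lambda_1/2$ by (\ref{time}). Lemma \ref{vanish} now gives $\lambda_1=0$, and $M$ has constant curvature by Theorem \ref{HKG}.

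Rescale so that the curvature is $-1$, and represent $\alpha$ and $\sigma$ by matrices in $\mathrm{SL}_2(\R)$. Then $e^{\ell_M/2}$ is the spectral radius. If $\Pi$ is the spectral projection onto the top eigenline of $\alpha$, then (\ref{winding}) gives
$$W(n)=e^{n\beta(\sigma)}\,|\operatorname{tr}(\Pi\sigma^n)|^{2c}=Ce^{\kappa n}\big(1+ae^{-n\ell_M(\sigma)}\big)^{2c}$$
for large $n$. Here $C$ and $a$ are nonzero, because $\alpha$ and $\sigma$ have no common fixed point. Since $2c<0$, no coefficient of the binomial series vanishes. So $Z$ has a pole at $k\ell_M(\sigma)-\kappa$ for every $k\geq0$, contradicting Theorem \ref{poles}. This proves Theorem \ref{main}. \qed

\subsection{Application -- the classical measures}

\begin{proof}[Proof of Corollary \ref{classical}]
Apply Theorem \ref{main} with $F=0$ and with $F=-U$. On a surface, the harmonic measures of Brownian motion depend only on the conformal class. They are therefore the visual measures of the hyperbolic metric in that class, and the case $F=-U$ for that metric applies. Finally, entropy is at most drift times volume entropy, with equality only if $\nu$ is equivalent to the Patterson--Sullivan measure \cite{GT}.
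\end{proof}

\section{\bf Green metrics and poles}\label{proofpoles}

We now prove Theorem \ref{poles}. We write $Z$ as a matrix coefficient of a twisted Green operator on the cylinder $Y=\langle\sigma\rangle\backslash\Gamma$. Far from the core of the cylinder the twist is too weak to matter, so the poles are zeros of a finite determinant. Bounding them by Jensen's formula follows the standard method for counting scattering resonances, as in \cite{GZ}.

\subsection{Twisting the walk}

Let $r$ be the distance in $\H^2$ to the axis of $\sigma$. Let $\tau$ be the coordinate given by orthogonal projection to the axis, scaled so that $\tau(\sigma x)=\tau(x)+1$. In Fermi coordinates, $|\nabla\tau|$ is a constant multiple of $1/\cosh r$, and the area of $\{r\leq t\}$ modulo $\sigma$ is a constant multiple of $\sinh t$. Hence
\begin{equation}\label{geom}
|\tau(x\gamma)-\tau(x)|\leq Ce^{-r(x)}\quad\text{if }\mu(\gamma)>0,\qquad\quad\#\{x\in Y: r(x)\leq t\}\leq Ce^t.
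\end{equation}
Throughout this proof, $C$ denotes constants independent of $s$ and $E$.

Apply Lemma \ref{cutoff} with $\xi=\alpha^-$ and $\eta=\alpha^+$. Choose the half-planes more than $2J$ apart, with closures that avoid $\sigma^\pm$. Then $\tau$ is bounded on the supports of $a$ and $b$, and $\sigma^nH^+$ is far from $H^-$ for large $n$. By (\ref{Wdelta}), for such $n$,
$$W(n)=w(n)/w(0),\qquad\text{where } w(n)=\langle a,G\sigma^nb\rangle.$$

For $s\in\C$, define an operator on $\ell^2(Y)$ by
$$P_sf(x)=\sum_\gamma\mu(\gamma)e^{s(\tau(x\gamma)-\tau(x))}f(x\gamma).$$
It is an entire function of $s$. Since $\langle\sigma\rangle$ is amenable, $\|P_0\|\leq\rho$, so $\|P_s\|<1$ for small $s$. Let $a_s$ and $b_s$ be the functions on $Y$ obtained by summing $e^{s\tau}a$ and $e^{-s\tau}b$ over the cosets. Each sum has boundedly many nonzero terms, so $a_s$ and $b_s$ are entire functions with values in $\ell^2(Y)$. Expanding the Neumann series gives, for small $s$,
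\begin{equation}\label{bloch}
\sum_{n\in\mathbb Z}w(n)e^{sn}=\big\langle a_s,(1-P_s)^{-1}b_s\big\rangle.
\end{equation}
The same formula with $|a|$, $|b|$ and $\Re s$ shows that the sum converges absolutely for $|\Re s|<\epsilon$, for some $\epsilon>0$. So $Z$ is holomorphic for $\Re s<\epsilon$, while the part of (\ref{bloch}) with $n<n_0$ is holomorphic for $\Re s>-\epsilon$. It remains to continue the right hand side of (\ref{bloch}) and count its poles.

\subsection{Counting the poles}

Let $E\geq2$ and $|s|\leq4E$. Put $Y_E=\{x\in Y: r(x)\leq\log E+C_0\}$, and let $\Pi$ be the orthogonal projection onto $\ell^2(Y_E)$. By (\ref{geom}), $\#Y_E\leq CE$. If the constant $C_0$ is large enough, then (\ref{geom}) also shows that the exponential factors in $P_s$ are within $(1-\rho)/2$ of $1$ at all $x\notin Y_E$. Right multiplication by $\gamma$ permutes $Y$, so
$$\|(1-\Pi)P_s\|\leq(1+\rho)/2<1.$$
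Thus $R_s=(1-(1-\Pi)P_s)^{-1}$ is holomorphic in $s$, with $\|R_s\|\leq C$. We have
$$1-P_s=(1-A_s)R_s^{-1},\qquad\text{where } A_s=\Pi P_sR_s.$$
Let $N_s$ be the restriction of $1-A_s$ to the finite-dimensional invariant subspace $\ell^2(Y_E)$, and put $D(s)=\det N_s$. Then
$$(1-P_s)^{-1}=R_s\big(1+N_s^{-1}A_s\big).$$
By Cramer's rule, $D(s)(1-P_s)^{-1}$ is holomorphic for $|s|\leq 4E$.

We estimate $D$ from both sides. By (\ref{geom}), the row of $N_s$ indexed by $x$ has norm at most $C\exp(CEe^{-r(x)})$. Hadamard's inequality and (\ref{geom}) then give
$$\log|D(s)|\leq\sum_{x\in Y_E}\big(C+CEe^{-r(x)}\big)\leq CE\log E.$$
On the other hand, $N_0^{-1}$ is a restriction of $R_0^{-1}(1-P_0)^{-1}$, so it has norm at most $C$. Hence $\log|D(0)|\geq-CE$. By Jensen's formula, $D$ has at most $CE\log E$ zeros in the disc $|s|\leq2E$.

Since $E$ is arbitrary, $Z$ is meromorphic on $\C$, and it has at most $CE\log E$ poles with $\Re s>0$ and $|s|\leq2E$. But $Z$ has period $2\pi i$. Each pole with $0<\Re s\leq E$ therefore has at least $E/\pi-1$ translates in this disc, all of the same order. So there are $O(\log E)$ such poles modulo $2\pi i$, and Theorem \ref{poles} is proved. \qed

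\subsection{Application -- discrete subgroups in higher rank}

A {\it coarse Iwasawa Patterson--Sullivan measure} is a probability measure $m$ on the Furstenberg boundary such that $d\gamma_*m/dm\asymp\exp(-\phi(B(\gamma^{-1},\cdot)))$, uniformly in $\gamma\in\Gamma$. Here $B$ is the Iwasawa cocycle and $\phi$ is a linear form on the Cartan subspace. Kim and Zimmer \cite{KZ} prove the analogue of Lemma \ref{AI}: if $\Gamma$ is Zariski dense, discrete and hyperbolic, and $m$ is not singular to the stationary measure, then $d_\mu(e,\gamma)$ is within a bounded distance of the value of $\phi$ on the Cartan projection of $\gamma$.

\begin{proof}[Proof of Corollary \ref{higher}]
Suppose the two measures are not singular. Applying the result just quoted to the powers of $\gamma$, we see that $\ell_\mu(\gamma)$ is the value of $\phi$ on the Jordan projection of $\gamma$. There are finitely many proximal irreducible representations $V_i$ of $\mathbf G$ whose highest restricted weights form a basis of the dual of the Cartan subspace \cite[Chapter 6]{BQ}. Hence
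$$\ell_\mu(\gamma)=\sum_ic_i\log\operatorname{rad}V_i(\gamma)$$
for some real numbers $c_i$, where $\operatorname{rad}$ is the spectral radius.

By Zariski density, $\Gamma$ contains a loxodromic element $\sigma$ \cite[Chapter 6]{BQ}, and a conjugate $\alpha$ of $\sigma$ whose attracting and repelling flags are opposite to both of those of $\sigma$. These elements have no common power, and so no common fixed point in $\partial\Gamma$. Let $\Pi_i$ be the spectral projection onto the top eigenline of $V_i(\alpha)$. Continuity of the spectral radius gives, for large $n$,
$$W(n)=\prod_i\big|\operatorname{tr}\big(\Pi_iV_i(\sigma)^n\big)\big|^{-c_i}.$$

The matrix $V_i(\sigma)$ is diagonalizable over $\C$. Its eigenvalues of largest and smallest modulus are simple, and both occur in the trace with nonzero coefficient, because the flags are opposite. Factoring out the largest ones, we get
$$W(n)=Ce^{-n\ell_\mu(\sigma)}\,\Psi(n),\qquad\Psi=\prod_i(1+\epsilon_i)^{-c_i},$$
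where $\epsilon_i(n)$ is a finite sum of terms $az^n$ with $0<|z|<1$. Call $\log|z|$ the {\it level} of such a term. The lowest level of $\epsilon_i$ carries a single term, and equals $-m_i$, where $m_i=\log\operatorname{rad}V_i(\sigma)+\log\operatorname{rad}V_i(\sigma^{-1})$. Note that
$$L:=\sum_ic_im_i=\ell_\mu(\sigma)+\ell_\mu(\sigma^{-1})>0.$$

Expand $\Psi$ by the binomial series, as a formal sum of terms $az^n$ of level at most $0$. Only finitely many terms lie above any given level, and each nonzero term gives a pole of $Z$. Let $\partial$ be the derivation that multiplies each term by its level. Then
$$Q\,\partial\Psi=Q_1\Psi,\qquad\text{where }\ Q=\prod_i(1+\epsilon_i),\quad Q_1=-\sum_ic_i\,\partial\epsilon_i\prod_{j\neq i}(1+\epsilon_j).$$
The levels of $Q$ and $Q_1$ lie in $[-m,0]$, where $m=\sum_i m_i$. At level $-m$, the sum $Q$ has a single nonzero term $Q_*$, and $Q_1$ has the term $LQ_*$.

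Suppose that $\Psi$ has a nonzero part $\Psi_l$ at level $l$, but no terms at levels in $[l-m,l)$. Comparing the two sides at level $l-m$ gives $(l-L)Q_*\Psi_l=0$. This is impossible, since $l\leq0<L$. As level $0$ is occupied, the occupied levels tend to $-\infty$ with gaps at most $m$. So $Z$ has at least $E/m-O(1)$ poles modulo $2\pi i$ with $0<\Re s\leq E$, contradicting Theorem \ref{poles}.
\end{proof}

\section{\bf Concluding remarks}\label{remarks}

The proof shows that the Green metric of an admissible measure on $\pi_1(M)$ is never almost-isometric, by the orbit map, to a negatively curved Riemannian metric on $\tilde M$. Our invariant uses the marking in an essential way. Without equivariance, the universal covers of any two closed negatively curved surfaces become almost-isometric after rescaling \cite{LSvL}.

Dimension two enters through the count (\ref{geom}) and through the rigidity statements of Section \ref{rigidity}. We do not know how to replace the latter in higher dimensions.

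\begin{ques}
Does Corollary \ref{classical} hold for every closed negatively curved manifold?
\end{ques}

Lemma \ref{vanish} uses the expansion (\ref{exp}) to arbitrarily high order, so our argument needs $C^\infty$ data. Since the conclusion of Theorem \ref{main} fails for H\"older potentials, there is a threshold in between.

\begin{ques}
Can the hitting measure of an admissible random walk on a surface group be equivalent to the Gibbs measure of a $C^2$ potential?
\end{ques}

\begin{thebibliography}{99}

\bibitem{An} A. Ancona, {\it Positive harmonic functions and hyperbolicity}, Lecture Notes in Math. 1344, Springer, 1988, 1--23.

\bibitem{BLW} A. Banyaga, R. de la Llave and C. E. Wayne, {\it Cohomology equations near hyperbolic points and geometric versions of Sternberg linearization theorem}, J. Geom. Anal. 6 (1996).

\bibitem{Be} T. B\'enard, {\it Proof of the singularity conjecture for discrete subgroups of $\mathrm{SL}_2(\R)$}, arXiv:2609.17506.

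\bibitem{BQ} Y. Benoist and J.-F. Quint, {\it Random walks on reductive groups}, Springer, 2016.

\bibitem{BHM} S. Blach\`ere, P. Ha\"issinsky and P. Mathieu, {\it Harmonic measures versus quasiconformal measures for hyperbolic groups}, Ann. Sci. \'Ec. Norm. Sup\'er. 44 (2011).

\bibitem{Bo} N. Bogachev, {\it Singularity of harmonic measures for hyperbolic lattices}, arXiv:2609.40357.

\bibitem{DKL} J. De Simoi, V. Kaloshin and M. Leguil, {\it Marked length spectral determination of analytic chaotic billiards with axial symmetries}, Invent. Math. 233 (2023).

\bibitem{FH} P. Foulon and B. Hasselblatt, {\it Zygmund strong foliations}, Israel J. Math. 138 (2003).

\bibitem{GT} I. Gekhtman and G. Tiozzo, {\it Entropy and drift for Gibbs measures on geometrically finite manifolds}, Trans. Amer. Math. Soc. 373 (2020).

\bibitem{Gh} \'E. Ghys, {\it Flots d'Anosov dont les feuilletages stables sont diff\'erentiables}, Ann. Sci. \'Ec. Norm. Sup\'er. 20 (1987).

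\bibitem{GMM} S. Gou\"ezel, F. Math\'eus and F. Maucourant, {\it Entropy and drift in word hyperbolic groups}, Invent. Math. 211 (2018).

\bibitem{GZ} L. Guillop\'e and M. Zworski, {\it Upper bounds on the number of resonances for non-compact Riemann surfaces}, J. Funct. Anal. 129 (1995).

\bibitem{GL} Y. Guivarc'h and Y. Le Jan, {\it Sur l'enroulement du flot g\'eod\'esique}, C. R. Acad. Sci. Paris 311 (1990).

\bibitem{HK} S. Hurder and A. Katok, {\it Differentiability, rigidity and Godbillon--Vey classes for Anosov flows}, Publ. Math. IH\'ES 72 (1990).

\bibitem{INO} M. Izumi, S. Neshveyev and R. Okayasu, {\it The ratio set of the harmonic measure of a random walk on a hyperbolic group}, Israel J. Math. 163 (2008).

\bibitem{KL} V. Kaimanovich and V. Le Prince, {\it Matrix random products with singular harmonic measure}, Geom. Dedicata 150 (2011).

\bibitem{KLS} A. Kar, J.-F. Lafont and B. Schmidt, {\it Rigidity of almost-isometric universal covers}, Indiana Univ. Math. J. 65 (2016).

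\bibitem{KZ} D. M. Kim and A. Zimmer, {\it Rigidity for Patterson--Sullivan systems with applications to random walks and entropy rigidity}, arXiv:2505.16556.

\bibitem{KT} P. Kosenko and G. Tiozzo, {\it Singularity of harmonic measure for finitely supported random walks}, arXiv:2609.19115.

\bibitem{LSvL} J.-F. Lafont, B. Schmidt and W. van Limbeek, {\it Quasicircle boundaries and exotic almost-isometries}, Ann. Inst. Fourier 67 (2017).

\bibitem{Le} F. Ledrappier, {\it Structure au bord des vari\'et\'es \`a courbure n\'egative}, S\'emin. Th\'eor. Spectr. G\'eom. 13 (1995).

\bibitem{LMM} R. de la Llave, J. M. Marco and R. Moriy\'on, {\it Canonical perturbation theory of Anosov systems and regularity results for the Liv\v sic cohomology equation}, Ann. of Math. 123 (1986).

\bibitem{Ot} J.-P. Otal, {\it Sur la g\'eom\'etrie symplectique de l'espace des g\'eod\'esiques d'une vari\'et\'e \`a courbure n\'egative}, Rev. Mat. Iberoamericana 8 (1992).

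\bibitem{PPS} F. Paulin, M. Pollicott and B. Schapira, {\it Equilibrium states in negative curvature}, Ast\'erisque 373 (2015).

\bibitem{St} S. Sternberg, {\it The structure of local homeomorphisms, III}, Amer. J. Math. 81 (1959).

\bibitem{Wo} W. Woess, {\it Random walks on infinite graphs and groups}, Cambridge University Press, 2000.

\end{thebibliography}

\end{document}
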